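\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}

\title{A Lee--Yang theorem for Coulomb gases\\ in planar dielectrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ unit charges in a planar medium whose permittivity $\sigma$ is
measurable and possibly anisotropic. The charges interact through the Green
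function $G_\sigma$ of $-\operatorname{div}(\sigma\nabla)$ and have joint law
\[
 \frac1Z\,\exp\Bigl(-\beta\sum_{i<j}G_\sigma(x_i,x_j)\Bigr)\prod_{i=1}^N\mu(dx_i).
\]
We show that this gas is negatively associated for every $N$ and every $\mu$ if
and only if
\[
 \beta\le 2\sqrt{\det\sigma}\quad\text{almost everywhere},
\]
and that this is also the exact condition for the Lee--Yang property. The result
covers the plasma near a dielectric wall and the $O(n)$ matrix model for
$0\le n\le2$. It comes from a comparison, valid at every temperature, between an
arbitrary medium and a homogeneous one.

By letting $\sigma$ become infinite on a family of conductors, we also obtain a
zero-free tube for the theta functions $\theta(\cdot\,|\,t\tau)$, $0<t\le1$, of
every real algebraic curve with the maximal number of ovals.
\end{abstract}

\tableofcontents

\section{Introduction}

Lee and Yang showed in 1952 that the partition function of a ferromagnet does not
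vanish in a large region of complex external fields \cite{LY}. For repulsive
systems the corresponding property is that the partition function does not vanish
when all activities lie in a half-plane. This paper determines which
two-dimensional Coulomb systems have that property.

A \emph{permittivity} is a measurable function $\sigma$ from $\C\cong\R^2$ to the
symmetric $2\times2$ matrices with $K^{-1}I\le\sigma\le KI$ for some constant $K$.
Let $G_\sigma$ be its Green function, normalized by
$-\operatorname{div}(\sigma\nabla G_\sigma(x,\cdot))=2\pi\delta_x$. We construct it
in Section~\ref{sec:green}. The Coulomb gas in the medium $\sigma$, at inverse
temperature $\beta>0$, is the law
\begin{equation}\label{eq:gas}
 \frac1Z\prod_{1\le i<j\le N}e^{-\beta G_\sigma(x_i,x_j)}\prod_{i=1}^N\mu(dx_i).
\end{equation}
Here $\mu$ is any sigma-finite Borel measure for which $0<Z<\infty$, and
configurations in which two particles coincide have weight $0$. The measure $\mu$
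contains the external potential and all self-interaction terms. The choice
$\sigma=I$ gives the weight $\prod|x_i-x_j|^\beta$. A piecewise constant $\sigma$
gives the systems with image forces, whose exactly solvable cases are surveyed in
\cite[Chapter 15]{Forrester}.

When $\sigma=I$ and $\beta=2$ the gas is determinantal. Determinantal measures with
Hermitian kernel are negatively associated by work of Lyons \cite{Lyons}. Borcea,
Br\"and\'en and Liggett later showed that this follows from the location of the
zeros alone.

\begin{proposition}[Borcea--Br\"and\'en--Liggett, {\cite[Theorem 4.9]{BBL}}]
\label{prop:BBL}
Suppose the generating polynomial of a probability measure on $\{0,1\}^n$ has no
zero with all coordinates in the open upper half-plane. Then the measure is
negatively associated.
\end{proposition}

Measures satisfying this hypothesis are called strongly Rayleigh. There is a good
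deal of work on related properties of gases that are not determinantal. Jancovici
expanded the pair correlation of the homogeneous plasma around $\beta=2$ and
predicted that oscillations begin there \cite{Jancovici}. A theorem of Purbhoo on
totally nonnegative matrices gives the strong Rayleigh property for $\beta=1$ and
particles on a line \cite{Purbhoo}. For $0<\beta\le2$ on a line, Zhang
\cite{Zhang} shows that the partition function is Lorentzian in the sense of
\cite{BH}, a weaker property which does not imply negative correlation. The paper
\cite{Indep} proves a Lee--Yang theorem on the line for activities that are
constant on three intervals, and observes that four intervals fail when $\beta>2$.
Boursier and Lebl\'e establish a fluid phase for the homogeneous plasma by
$\bar\partial$-estimates in which the condition $\beta\le2$ appears \cite{BL}.

These results all concern a homogeneous medium and use the Vandermonde form of the
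weight. Once the permittivity varies, the weight is in general no longer a power of
a determinant, even for a single flat wall. Outside the solvable cases, we know of
no published result deciding whether such a gas is negatively correlated.

\subsection{Notation}

For $S\subset[n]=\{1,\dots,n\}$ write $z^S=\prod_{j\in S}z_j$. Given a real
symmetric $n\times n$ matrix $W$ and $0\le N\le n$, set
\[
 F_W(z)=F_{W,N}(z)=\sum_{|S|=N}\exp\Bigl(-\sum_{i<j,\ i,j\in S}W_{ij}\Bigr)z^S .
\]
For $0<\alpha\le\pi/2$ let $\Sigma_\alpha=\{z\ne0:|\arg z|<\alpha\}$. We call $W$
\emph{$\alpha$-stable} if no $F_{W,N}$ vanishes on $\Sigma_\alpha^n$, and
\emph{stable} if this holds with $\alpha=\pi/2$.

We write $W\sim W'$ if $W'_{ij}=W_{ij}+a_i+a_j$ for some real $a_i$ and all
$i\ne j$. This change multiplies each variable of $F_W$ by a positive constant, so
it preserves $\alpha$-stability. We use the same symbol for kernels.

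The number of particles in a Borel set $B$ is $X(B)$. The gas is \emph{negatively
associated} if, for all disjoint $B_1,\dots,B_r$, any nondecreasing function of
$X(B_1),\dots,X(B_k)$ and any nondecreasing function of
$X(B_{k+1}),\dots,X(B_r)$ have nonpositive covariance.

\subsection{Goals and Results}

Our goal is a criterion that assumes no smoothness, symmetry or isotropy of the
medium. It turns out that only the determinant of $\sigma$ matters.

\begin{theorem}\label{thm:main}
Let $\sigma$ be a permittivity and let $\beta>0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\det\sigma\ge\beta^2/4$ almost everywhere.
\item[(b)] For all $N$ and $\mu$, and every bounded Borel function $z$ with
$\Real z>0$, the gas \eqref{eq:gas} satisfies $\Exp\prod_{i=1}^Nz(x_i)\neq0$.
\item[(c)] For all $N$ and $\mu$, the gas \eqref{eq:gas} is negatively associated.
\item[(d)] For $N=2$ and every $\mu$ carried by four points, the occupation numbers
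of any two of these points have nonpositive covariance.
\end{enumerate}
When these hold, $X(B)$ is distributed as a sum of independent Bernoulli variables
for every Borel set $B$.
\end{theorem}

In particular, under (a) any sequence of particle counts with diverging variance
satisfies the central limit theorem. The simplest inhomogeneous medium already
gives several classical models.

\begin{corollary}\label{cor:wall}
Let $-1<\lambda\le1$. Suppose that $0<\beta\le2$ if $\lambda\ge0$, and that
$0<\beta\le2(1+\lambda)/(1-\lambda)$ if $\lambda<0$. Then the gas in the open upper
half-plane with weight
\[
 \prod_{i<j}|x_i-x_j|^{\beta}\,|x_i-\bar x_j|^{-\lambda\beta}
\]
satisfies (b), (c) and the last assertion of Theorem~\ref{thm:main}. In particular
this holds, for any reference measure on $(0,\infty)$ and any real $n\in[0,2]$, for
the weight $\prod_{i<j}(s_i-s_j)^2(s_i+s_j)^{-n}$.
\end{corollary}

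The last weight is that of the $O(n)$ matrix model \cite{Kostov}, and $n=1$ gives
the Bures ensemble. Theorem~\ref{thm:main} is deduced from the following
comparison, which holds at all temperatures.

\begin{theorem}\label{thm:compare}
Fix $\beta>0$, $n\ge1$ and $0<\alpha\le\pi/2$. Suppose that the matrix
$(-\beta\log|x_i-x_j|)_{i\neq j}$ is $\alpha$-stable for every choice of at most
$n$ distinct points. Then so is $(\beta G_\sigma(x_i,x_j))_{i\ne j}$, for every
permittivity with $\det\sigma\ge1$ almost everywhere.
\end{theorem}

The proof follows the zero of smallest argument while the medium is deformed. The
response of this zero to a change of $\sigma$ at a point is a quadratic form on
$\R^2$, and we show that this form has at most one positive eigenvalue. So at each
point there is a direction in which $\sigma$ can be lowered without increasing the
argument of the zero. We lower it until $\det\sigma=1$, and the medium is then
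homogeneous in isothermal coordinates.

Two ingredients have familiar relatives. Hessians with one positive eigenvalue are
central to the theory of hyperbolic and Lorentzian polynomials \cite{BH}.
Isothermal coordinates are a standard tool in anisotropic conductivity problems
\cite{Sylvester}.

\subsubsection{Theta functions of real curves}

Let $K_0,\dots,K_g\subset\C$ be disjoint closed Jordan domains with smooth
boundaries. For $1\le a\le g$, let $\omega_a$ be the bounded continuous function
that equals $1$ on $K_a$, equals $0$ on the other $K_b$, and is harmonic elsewhere.
Set
\[
 C_{ab}=\int\nabla\omega_a\cdot\nabla\omega_b,\qquad \tau=2iC^{-1},\qquad
 \theta(\zeta\,|\,\tau)=\sum_{q\in\Z^g}e^{\pi i\,q^T\tau q+2\pi i\,q\cdot\zeta}.
\]
The matrix $\tau$ is the period matrix of the Schottky double of the complement of
$\bigcup K_a$, with $\partial K_1,\dots,\partial K_g$ as $A$-cycles. Every real
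algebraic curve of genus $g$ with $g+1$ ovals is such a double.

\begin{theorem}\label{thm:theta}
If $0<t\le1$, then $\theta(\zeta\,|\,t\tau)\neq0$ whenever the numbers
$0,\Real\zeta_1,\dots,\Real\zeta_g$ lie in an open interval of length $1/2$. For
every $t>1$ this fails for some curve of genus $3$.
\end{theorem}

The case $t=1$ belongs to the classical theory of real curves
\cite[Chapter 6]{Fay}, and we claim no novelty for it. For $t<1$ the matrix
$t\tau$ need not be the period matrix of any curve. Theta functions with such a
rescaled period matrix describe the filling numbers of multi-cut $\beta$-ensembles,
with $t=\beta/2$ \cite{BG}.

\subsection{Organization}

Section~\ref{sec:sectors} concerns only the polynomials $F_W$, and computes how
their zero of smallest argument moves with $W$. Section~\ref{sec:green} collects
the facts we need about Green functions. These two sections are independent, and
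they are combined in Section~\ref{sec:lower} to prove Theorem~\ref{thm:compare}.
Theorem~\ref{thm:main} and Corollary~\ref{cor:wall} are proved in
Section~\ref{sec:gases}, and Theorem~\ref{thm:theta} in Section~\ref{sec:theta}.

\section{Zero-free sectors}\label{sec:sectors}

\subsection{Minors and compactness}

Since $F_W$ is positive on positive vectors, Hurwitz's theorem shows that a limit
of $\alpha$-stable matrices is $\alpha$-stable. We also need the following identity.
For disjoint $P,B\subset[n]$, the terms of $F_{W,N}$ with $P\subset S\subset P\cup B$
sum to
\begin{equation}\label{eq:minor}
 c\,z^P\,F_{W|_B,\,N-|P|}\bigl((c_jz_j)_{j\in B}\bigr),\qquad
 c_j=\exp\Bigl(-\sum_{i\in P}W_{ij}\Bigr),
\end{equation}
where $c>0$ and $W|_B$ is the principal submatrix indexed by $B$.

For the rest of this section fix $n\ge2$, $1\le N\le n$ and $\alpha$. Let $\WW$ be
the set of matrices all of whose proper principal submatrices are $\alpha$-stable.
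Define
\[
 A(W)=\inf\Bigl\{\max_j|\arg z_j| : z\in\Sigma_\alpha^n,\ F_W(z)=0\Bigr\},
\]
with $A(W)=\alpha$ if there is no such zero.

\begin{lemma}\label{lem:compact}
The function $A$ is lower semicontinuous at every $W\in\WW$. If $W\in\WW$ and
$A(W)<\alpha$, then the infimum is attained.
\end{lemma}

\begin{proof}
Let $W_k\to W$, and let $z^{(k)}$ be zeros of $F_{W_k}$ whose arguments are bounded
by some $\alpha'<\alpha$. By homogeneity we may assume that the $N$-th largest
modulus among the coordinates of $z^{(k)}$ is $1$. Along a subsequence, each
coordinate tends to $\infty$, to a nonzero limit, or to $0$. Let $P$ and $B$ be the
indices of the first and second kinds, so that $|P|<N\le|P|+|B|$.

Divide the equation $F_{W_k}(z^{(k)})=0$ by $(z^{(k)})^P$. Only the terms with
$P\subset S\subset P\cup B$ survive in the limit. By \eqref{eq:minor}, the matrix
$W|_B$ is not $\alpha$-stable. Hence $B=[n]$, and the subsequence converges to a
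zero of $F_W$ in $\Sigma_\alpha^n$. Both claims follow.
\end{proof}

\subsection{The extremal zero}

\begin{proposition}\label{prop:variation}
Let $W\in\WW$ with $A(W)<\alpha$. There is a real symmetric matrix $g$, with zero
diagonal and at most one positive eigenvalue, such that
\[
 A(W+\delta)\le A(W)+\sum_{i<j}g_{ij}\delta_{ij}+O(\|\delta\|^2)
\]
as the symmetric matrix $\delta$ tends to $0$.
\end{proposition}

\begin{proof}
Write $A=A(W)$ and $f(W,y)=F_W(e^{y_1},\dots,e^{y_n})$. Let $y=s+i\vartheta$ be a
zero with $\max|\vartheta_j|=A$. Then $A>0$, since $f$ is positive for real $y$.
Subscripts on $f$ denote derivatives in $y$ at this zero. The derivative $f_j$ is
the sum of the terms with $j\in S$, and $f_{ij}$ is the sum of those with
$i,j\in S$. Thus $f_{jj}=f_j$, and $\partial f/\partial W_{ij}=-f_{ij}$ for $i<j$.
Taking $P=\{j\}$ and $B=[n]\setminus\{j\}$ in \eqref{eq:minor} shows that
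$f_j\neq0$.

We begin with the first order conditions. Consider the convex cone
\[
 \mathcal C=\{v\in\C^n:\ \vartheta_j\Imag v_j<0\text{ whenever }|\vartheta_j|=A\}.
\]
Suppose $\sum f_jv_j=0$ for some $v\in\mathcal C$. Since $f_1\ne0$, there is a curve
of zeros of the form $y+tv+O(t^2)$. For small $t>0$ all its imaginary parts are
smaller than $A$ in modulus, which is impossible. So the image of $\mathcal C$
under $v\mapsto\sum f_jv_j$ is a convex subset of $\C$ that misses $0$. Hence there
is $\omega\ne0$ such that
\[
 \Imag\Bigl(\omega\sum_jf_jv_j\Bigr)\le0\qquad\text{for all }v\in\overline{\mathcal C}.
\]
The closure contains all real vectors, so each $m_j=\omega f_j$ is real. If
$|\vartheta_j|<A$, it also contains $\pm ie_j$, which would force $m_j=0$. Therefore
$\vartheta_j=\eps_jA$ with $\eps_j=\pm1$ for every $j$. Taking $v=-i\eps_je_j$
gives $\eps_jm_j>0$. We scale $\omega$ so that $\sum\eps_jm_j=1$, and define
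\[
 g_{ij}=\Imag(\omega f_{ij}).
\]
Note that $g_{jj}=\Imag m_j=0$.

Now consider the two real equations
\begin{equation}\label{eq:implicit}
 \omega f(W',s'+iA'\eps)=0
\end{equation}
near $(W',s',A')=(W,s,A)$. The derivative of the left side in $A'$ is $i$, and its
derivative in $s_1'$ is the nonzero real number $m_1$. So \eqref{eq:implicit}
determines $s_1'$ and $A'$ as smooth functions of $(W',s_2',\dots,s_n')$. By the
definition of $A(\cdot)$ we have $A(W')\le A'$.

First keep $s_2',\dots,s_n'$ fixed and put $W'=W+\delta$. The imaginary part of the
linearization of \eqref{eq:implicit} gives
$A'=A+\sum_{i<j}g_{ij}\delta_{ij}+O(\|\delta\|^2)$. This is the claimed bound.

Next keep $W'=W$ and move $(s_2',\dots,s_n')$ along a line. Let $v\in\R^n$ be the
initial velocity of $s'$. Differentiating \eqref{eq:implicit} once gives
$\dot A'=0$ and $\sum m_jv_j=0$, and every vector in this hyperplane arises as such
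a $v$. Differentiating twice and taking imaginary parts gives
\[
 \sum_{i,j}g_{ij}v_iv_j=-\ddot A'.
\]
Along this line $A'\ge A$, so $\ddot A'\ge0$. Thus $g$ is negative semidefinite on
a hyperplane, and it has at most one positive eigenvalue.
\end{proof}

\section{Green functions}\label{sec:green}

\subsection{Energies}

Let $\HH$ be the Hilbert space of functions $u\in H^1_{\rm loc}(\C)$ with
$\nabla u\in L^2$, taken modulo constants. A \emph{neutral charge} is a bounded,
compactly supported function $f$ with $\int f=0$. By the Poincar\'e inequality,
there is a unique $U_\sigma f\in\HH$ such that
\[
 \int\sigma\nabla U_\sigma f\cdot\nabla v=2\pi\int fv\qquad\text{for all }v\in\HH.
\]
The mutual energy of two neutral charges is the symmetric form
\[
 E_\sigma(f,f')=\int f'\,U_\sigma f
 =\frac1{2\pi}\int\sigma\nabla U_\sigma f\cdot\nabla U_\sigma f'.
\]
For $\sigma=I$ it has the kernel $-\log|x-y|$. Subtracting the defining equations
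for two permittivities with ellipticity constant $K$ gives
\begin{align}
 \|\nabla(U_{\sigma'}f-U_\sigma f)\|_2
 &\le K\|(\sigma'-\sigma)\nabla U_\sigma f\|_2,\label{eq:res1}\\
 E_{\sigma'}(f,f')-E_\sigma(f,f')
 &=-\frac1{2\pi}\int(\sigma'-\sigma)\nabla U_{\sigma'}f\cdot\nabla U_\sigma f'.
 \label{eq:res2}
\end{align}

\subsection{Point charges}

Let $m_{x,r}$ be the uniform probability density on the disc $B(x,r)$, and fix a
bounded, compactly supported probability density $m$. For $x\ne y$ define
\begin{equation}\label{eq:G}
 G_\sigma(x,y)=\lim_{r\to0}E_\sigma(m_{x,r}-m,\ m_{y,r}-m).
\end{equation}
Green functions for measurable coefficients go back to \cite{LSW}. We include the
short argument because we need uniformity in $\sigma$.

\begin{lemma}\label{lem:green}
The limit \eqref{eq:G} exists and is continuous off the diagonal. Changing $m$
replaces $G_\sigma$ by an equivalent kernel. If $\sigma_k\to\sigma$ almost
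everywhere with a common ellipticity constant, then
$G_{\sigma_k}(x,y)\to G_\sigma(x,y)$.
\end{lemma}

\begin{proof}
We use the De Giorgi--Nash--Moser estimates \cite[Chapter 4]{HanLin}. They bound the
interior H\"older norm of a solution of $-\operatorname{div}(\sigma\nabla u)=h$ by
$C(\|u\|_{L^1}+\|h\|_{L^\infty})$, with $C$ depending on $\sigma$ only through $K$.

Let $B$ be a large disc. These estimates and the energy bound show that $U_\sigma f$
has oscillation at most $C\|f\|_\infty$ on $B$, for every neutral $f$ supported in
$B$. For another such charge $f'$, symmetry gives
\[
 \Bigl|\int f\,U_\sigma f'\Bigr|=\Bigl|\int f'\,U_\sigma f\Bigr|
 \le C\|f'\|_1\|f\|_\infty .
\]
So $U_\sigma f'$, minus its mean over $B$, has $L^1(B)$ norm at most $C\|f'\|_1$.

Apply this to $f'=m_{y,r}-m$, which has $L^1$ norm at most $2$ and is bounded near
$x$ uniformly in small $r$. We find that $U_\sigma f'$ is H\"older continuous near
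$x$, uniformly in $r$ and $\sigma$. Hence replacing $m_{x,r}$ by $m_{x,r'}$ with
$r'<r$ changes the energy in \eqref{eq:G} by $O(r^\gamma)$ for some $\gamma>0$. The
same is true at $y$. So the limit exists, locally uniformly in $x\ne y$ and
uniformly over permittivities with constant $K$.

For fixed $r$ the energy is continuous in $(x,y)$. By \eqref{eq:res1},
\eqref{eq:res2} and dominated convergence, it is also continuous under almost
everywhere convergence of $\sigma$. This proves the first and third claims. The
second follows from bilinearity and the continuity of $U_\sigma(m-m')$.
\end{proof}

Clearly $G_{c\sigma}=c^{-1}G_\sigma$ for a constant $c>0$. When $\sigma$ is constant
and isotropic near the points, no limit is needed.

\begin{lemma}\label{lem:smear}
Suppose the discs $B(x_i,r)$, $1\le i\le n$, are disjoint and that $\sigma$ is a
constant multiple of $I$ on each of them. Put $f_i=m_{x_i,r}-m_{x_1,r}$. Then
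\[
 (G_\sigma(x_i,x_j))\sim(E_\sigma(f_i,f_j)).
\]
\end{lemma}

\begin{proof}
Take $m=m_{x_1,r}$. For $\rho<r$, the potential of $d_i=m_{x_i,\rho}-m_{x_i,r}$ is a
radial function $h_i$ which vanishes outside $B(x_i,r)$. So for $i\ne j$,
\[
 E_\sigma(f_i+d_i,f_j+d_j)=E_\sigma(f_i,f_j)-\int h_im-\int h_jm .
\]
The last two integrals converge as $\rho\to0$.
\end{proof}

\subsection{Media of determinant one}

Suppose that $\det\sigma=1$ almost everywhere. By the measurable Riemann mapping
theorem \cite[Chapters 5 and 16]{AIM}, there is a quasiconformal homeomorphism
$\Phi$ of $\C$ with $D\Phi\,\sigma\,D\Phi^T=(\det D\Phi)\,I$. The map
$v\mapsto v\circ\Phi$ is a bijection of $\HH$, and
\[
 \int\sigma\nabla(v\circ\Phi)\cdot\nabla(w\circ\Phi)=\int\nabla v\cdot\nabla w .
\]
Suppose also that $\sigma=I$ on the disjoint discs $B(x_i,r)$. Then $\Phi$ is
holomorphic on each of them, and
\[
 E_\sigma(f_i,f_j)=-\iint\log|\Phi(x)-\Phi(y)|\,f_i(x)f_j(y)\,dx\,dy .
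\]
For $i\ne j$, the logarithm is harmonic in each variable on
$B(x_i,r)\times B(x_j,r)$. Its average there is its value at the centers. Expanding
$f_i$ and $f_j$ therefore gives the following.

\begin{lemma}\label{lem:flat}
If $\det\sigma=1$ almost everywhere and $\sigma=I$ on the disjoint discs $B(x_i,r)$,
then $(E_\sigma(f_i,f_j))\sim(-\log|y_i-y_j|)$ for some distinct points
$y_1,\dots,y_n\in\C$.
\end{lemma}

\section{Lowering the permittivity}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
We use induction on $n$, the case $n=1$ being trivial. Fix distinct points
$x_1,\dots,x_n$, a number $1\le N\le n$, and a permittivity $\sigma_0$ with
$D=\det\sigma_0\ge1$. By Lemma~\ref{lem:green} and Hurwitz's theorem, we may assume
that $\sigma_0=I$ on small disjoint discs $B(x_i,r)$.

For any permittivity $\sigma$ that equals $I$ on these discs, put
\[
 W(\sigma)=\bigl(\beta E_\sigma(f_i,f_j)\bigr)_{i,j},\qquad A(\sigma)=A(W(\sigma)).
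\]
If $\det\sigma\ge1$, then $W(\sigma)\in\WW$ by Lemma~\ref{lem:smear} and the
induction hypothesis. We must show that $A(\sigma_0)=\alpha$. Suppose not, and
choose $\eta>0$ with $A(\sigma_0)+\eta<\alpha$.

Let $L$ be the essential supremum of $\log D$. Let $\PP$ be the set of pairs
$(t,\sigma)$, with $0\le t\le1$, such that
\[
 \det\sigma=D^{1-t},\qquad e^{-Lt}\sigma_0\le\sigma\le\sigma_0,\qquad
 A(\sigma)\le A(\sigma_0)+\eta t .
\]
The first two conditions force $\sigma=I$ on the discs. The set $\PP$ contains
$(0,\sigma_0)$. We order it by declaring
\[
 (t,\sigma)\preceq(t',\sigma')\quad\text{if}\quad t\le t'\ \text{ and }\
 e^{-L(t'-t)}\sigma\le\sigma'\le\sigma .
\]
Along a chain, $\sigma$ is a Lipschitz function of $t$ with values in $L^\infty$. It
therefore has a limit as $t$ tends to its supremum. The limiting pair lies in $\PP$
by \eqref{eq:res2} and Lemma~\ref{lem:compact}, and it is an upper bound for the
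chain. By Zorn's lemma, $\PP$ has a maximal element $(t,\sigma)$. Note that
$A(\sigma)<\alpha$.

We claim that $t=1$. Suppose $t<1$. Let $g$ be the matrix that
Proposition~\ref{prop:variation} provides for $W(\sigma)$, and let
$u_i=U_\sigma f_i$. At almost every point of the plane, consider the quadratic form
\[
 Q(\xi)=\sum_{i,j}g_{ij}\,(\xi\cdot\nabla u_i)(\xi\cdot\nabla u_j),\qquad\xi\in\R^2 .
\]
It is the pullback of $g$ by a linear map, so it has at most one positive
eigenvalue. Choosing an eigenvector for the smaller eigenvalue, we get a measurable
vector field $\xi$ with
\[
 Q(\xi)\le0\qquad\text{and}\qquad\xi^T\sigma^{-1}\xi=1 .
\]
For $0<h\le1-t$ define
\[
 \sigma_h=\sigma-(1-D^{-h})\,\xi\xi^T .
\]
The normalization of $\xi$ gives $\xi\xi^T\le\sigma$ and
$\det\sigma_h=D^{-h}\det\sigma$. Hence $\det\sigma_h=D^{1-t-h}$ and
$e^{-Lh}\sigma\le\sigma_h\le\sigma$.

By \eqref{eq:res1} and \eqref{eq:res2}, the matrix $\delta=W(\sigma_h)-W(\sigma)$ is
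$O(h)$, and
\[
 \delta_{ij}=\frac{\beta}{2\pi}\int(1-D^{-h})(\xi\cdot\nabla u_i)(\xi\cdot\nabla u_j)
 +O(h^2).
\]
Since $g$ has zero diagonal, Proposition~\ref{prop:variation} gives
\[
 A(\sigma_h)\le A(\sigma)+\frac{\beta}{4\pi}\int(1-D^{-h})\,Q(\xi)+O(h^2)
 \le A(\sigma)+O(h^2).
\]
For small $h$ the right side is at most $A(\sigma_0)+\eta(t+h)$. So
$(t+h,\sigma_h)$ belongs to $\PP$, contradicting maximality.

Thus $t=1$ and $\det\sigma=1$. By Lemma~\ref{lem:flat}, $W(\sigma)$ is equivalent to
a matrix $(-\beta\log|y_i-y_j|)$, which is $\alpha$-stable by hypothesis. This
contradicts $A(\sigma)<\alpha$.
\end{proof}

\begin{corollary}\label{cor:stable}
If $\det\sigma\ge\beta^2/4$ almost everywhere, then $(\beta G_\sigma(x_i,x_j))$ is
stable for all distinct $x_1,\dots,x_n$.
\end{corollary}

\begin{proof}
Let $v_j=(1,x_j,\dots,x_j^{N-1})^T$. By the Cauchy--Binet formula,
\[
 \sum_{|S|=N}z^S\prod_{i<j,\ i,j\in S}|x_i-x_j|^2
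 =\det\Bigl(\sum_{j=1}^nz_jv_jv_j^*\Bigr).
\]
If all $\Real z_j>0$, the matrix on the right has positive definite Hermitian part,
so it is invertible. Hence the hypothesis of Theorem~\ref{thm:compare} holds at
inverse temperature $2$ with $\alpha=\pi/2$. Apply the theorem to $2\sigma/\beta$,
noting that $2G_{2\sigma/\beta}=\beta G_\sigma$.
\end{proof}

\section{The gases}\label{sec:gases}

\subsection{General reference measures}

\begin{proposition}\label{prop:continuum}
Let $w$ be a symmetric Borel kernel, defined off the diagonal of a Borel subset of
$\C$. Suppose that $(w(x_i,x_j))$ is stable for all distinct $x_1,\dots,x_n$. Then
the gas with pair weight $e^{-w}$ satisfies (b), (c) and the last assertion of
Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Write $z=a+ib$ with $a>0$, and consider the polynomial
\[
 p(t)=\int\prod_i\bigl(ta(x_i)+ib(x_i)\bigr)\prod_{i<j}e^{-w(x_i,x_j)}\prod_i\mu(dx_i).
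\]
Its leading coefficient is positive. For (b) it suffices to show that $p$ has no
zero with $\Real t>0$. If $\mu$ has finite support, this is the hypothesis.

If $\mu$ is a probability measure, replace it by the empirical measure of $n$
independent samples. Terms with a repeated point have weight $0$. So the strong law
for $U$-statistics \cite[Section 5.4]{Serfling} shows that the coefficients of the
resulting polynomials converge almost surely to those of $p$. Hurwitz's theorem
gives the claim. A general $\mu$ is an increasing limit of finite measures, and the
same theorem applies again. This proves (b).

Now let $B_0,\dots,B_r$ partition the space. By (b), the homogeneous polynomial
$\Exp\prod_az_a^{X(B_a)}$ has no zero with all $\Real z_a>0$. Form a random element
of $\{0,1\}^{(r+1)N}$ by placing $X(B_a)$ ones uniformly at random in the $a$-th
block of $N$ coordinates. Its generating polynomial is the polarization of the
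previous one. By the Grace--Walsh--Szeg\H{o} theorem it has no zero with all
variables in the right half-plane. By homogeneity the same is true for the upper
half-plane. Proposition~\ref{prop:BBL} applies, and the $X(B_a)$ are sums over
disjoint blocks. This proves (c).

Finally, if $z\notin(-\infty,0]$, then $z$ and $1$ can be rotated together into the
right half-plane. So all zeros of $\Exp z^{X(B)}$ lie in $(-\infty,0]$. This
polynomial is therefore a product of Bernoulli generating functions.
\end{proof}

\subsection{Failure above the threshold}

Four points at the corners of a square, with pair weight $|x-y|^b$ and $N=2$, give
the polynomial
\begin{equation}\label{eq:square}
 2^{b/2}(z_1+z_3)(z_2+z_4)+2^{b}(z_1z_3+z_2z_4).
\end{equation}
Up to a rescaling of variables, this is the example of \cite[Example 13.1]{COSW}
that is used in \cite{Indep}. With unit masses at the four points, the covariance of
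the occupation numbers of points $1$ and $3$ has the sign of $2^{2b}-2^{b+2}$. It is
positive when $b>2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Corollary~\ref{cor:stable} and Proposition~\ref{prop:continuum} show that (a)
implies (b) and the last assertion. The proof of that proposition derives (c) from
(b), and (c) clearly implies (d).

Suppose (a) fails. Choose a Lebesgue point $x_0$ of $\sigma$ at which
$\sigma_*=\sigma(x_0)$ satisfies $b:=\beta/\sqrt{\det\sigma_*}>2$. The permittivities
$\sigma_\eps(x)=\sigma(x_0+\eps x)$ converge to $\sigma_*$ almost everywhere along a
sequence $\eps\to0$. The Dirichlet integral is invariant under similarities, and the
Green function of a constant medium is explicit. This gives
\[
 G_{\sigma_\eps}(x,y)\sim G_\sigma(x_0+\eps x,x_0+\eps y),\qquad
 \beta G_{\sigma_*}(x,y)\sim-b\log|\sigma_*^{-1/2}(x-y)| .
\]
Take $x_k=\sigma_*^{1/2}(i^k)$ for $1\le k\le4$. By Lemma~\ref{lem:green}, we can put
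positive masses on the points $x_0+\eps x_k$ so that the generating polynomial of
the two-particle gas converges, up to normalization, to \eqref{eq:square}. So (d)
fails for small $\eps$ in the sequence.
\end{proof}

\begin{remark}
The necessity of (a) uses the freedom to choose $\mu$. For one fixed reference
measure, the gas may be negatively associated although (a) fails. We do not address
that question.
\end{remark}

\subsection{The dielectric wall}

\begin{proof}[Proof of Corollary~\ref{cor:wall}]
First let $|\lambda|<1$. Take $\sigma=I$ in the upper half-plane and
$\sigma=\frac{1+\lambda}{1-\lambda}I$ in the lower one. The assumption on $\beta$ is
then exactly (a). For a neutral charge $f$ in the upper half-plane, the method of
images gives
\[
 U_\sigma f(x)=
 \begin{cases}
 -\int\bigl(\log|x-y|-\lambda\log|x-\bar y|\bigr)f(y)\,dy,&\Imag x>0,\\[2pt]
 -(1-\lambda)\int\log|x-y|\,f(y)\,dy,&\Imag x<0.
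 \end{cases}
\]
Indeed, both the potential and the normal flux match on the real axis. Hence
$G_\sigma(x,y)\sim-\log|x-y|+\lambda\log|x-\bar y|$ in the upper half-plane. By
Corollary~\ref{cor:stable}, $\beta$ times this kernel gives stable matrices. Letting
$\lambda\uparrow1$ extends this to $\lambda=1$. Now apply
Proposition~\ref{prop:continuum}. For the last statement, take $x_j=is_j$,
$\beta=2$ and $\lambda=n/2$.
\end{proof}

\section{Conductors and theta functions}\label{sec:theta}

In this section we prove Theorem~\ref{thm:theta}. We first turn the domains $K_a$
into perfect conductors, and then let each of them hold many particles. At the end
we shrink the conductors to show that the range of $t$ cannot be enlarged.

Put $\beta=2t$. Let $P=2\pi C^{-1}$, extended by zeros to the index $0$. For
$z=(z_0,\dots,z_g)$ define
\[
 \Theta(z)=\sum_{\substack{q\in\Z^{g+1}\\ q_0+\dots+q_g=0}}
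 e^{-\frac\beta2q^TPq}\prod_{a=0}^gz_a^{q_a}.
\]
If $z_a=e^{2\pi i(\zeta_a-c)}$ with $\zeta_0=0$ and $c\in\R$, then
$\Theta(z)=\theta(\zeta\,|\,t\tau)$. So the zero-free statement in
Theorem~\ref{thm:theta} says precisely that $\Theta(z)\ne0$ when all $\Real z_a>0$.

\subsection{Perfect conductors}

Let $\sigma_M=(1+M)I$ on $\bigcup K_a$ and $\sigma_M=I$ elsewhere. Let $f$ be a
neutral charge supported in $\bigcup K_a$, and set $q_a=\int_{K_a}f$. The energy
\[
 E_{\sigma_M}(f,f)=\sup_{v\in\HH}
 \Bigl\{2\int fv-\frac1{2\pi}\int\sigma_M\nabla v\cdot\nabla v\Bigr\}
\]
decreases as $M\to\infty$. The maximizers $v_M$ are bounded in $\HH$, and
$M\int_{K_a}|\nabla v_M|^2$ is bounded, so any weak limit is constant on each $K_a$.
By weak lower semicontinuity, the limiting energy is the supremum over such
functions. Using the Dirichlet principle, we get
\begin{equation}\label{eq:conductor}
 \lim_{M\to\infty}E_{\sigma_M}(f,f)
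 =\sup_{c\in\R^g}\Bigl\{2\sum_{a=1}^gc_aq_a-\frac1{2\pi}c^TCc\Bigr\}=q^TPq .
\end{equation}

Now let $t\le1$. Choose $2\ell$ distinct points in the interior of each $K_a$, with
$x_1\in K_0$, and let $a(i)$ be the index of the domain containing $x_i$. The
matrices $(\beta G_{\sigma_M}(x_i,x_j))$ are stable by Corollary~\ref{cor:stable}.
By Lemma~\ref{lem:smear} and the polarized form of \eqref{eq:conductor}, they are
equivalent to matrices that converge to $(\beta P_{a(i)a(j)})$. So this last matrix
is stable.

\subsection{Many particles}

Take $N=(g+1)\ell$, and give every point in $K_a$ the same variable $z_a$. If $S$
contains $\ell+q_a$ points of $K_a$, then
\[
 \sum_{i<j,\ i,j\in S}P_{a(i)a(j)}=\tfrac12q^TPq+(\text{an affine function of }q).
\]
We absorb the affine part by rescaling the $z_a$ by positive constants, and divide
by a monomial. It follows that
\[
 \sum_{q_0+\dots+q_g=0}e^{-\frac\beta2q^TPq}
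 \prod_{a=0}^g\frac{\binom{2\ell}{\ell+q_a}}{\binom{2\ell}{\ell}}\,z_a^{q_a}\ne0
 \qquad\text{when all }\Real z_a>0 .
\]
The ratios of binomial coefficients are at most $1$ and tend to $1$ as
$\ell\to\infty$. So these sums converge locally uniformly to $\Theta$. Since
$\Theta(1,\dots,1)>0$, Hurwitz's theorem proves the first statement of
Theorem~\ref{thm:theta}.

\subsection{Small conductors}

Finally let $t>1$ and $g=3$, and let $K_a$ be the disc of radius $\eps$ centered at
$x_a=i^a$. Given $q$ with $\sum q_a=0$, spread the charge $q_a$ uniformly on
$\partial K_a$. The energy of this distribution is
\[
 Q_\eps(q)=|q|^2\log\frac1\eps-2\sum_{a<b}q_aq_b\log|x_a-x_b| .
\]
It is the maximum over $v\in\HH$ of the concave functional
$2\sum_aq_a\bar v_a-\frac1{2\pi}\int|\nabla v|^2$, where $\bar v_a$ is the mean of
$v$ on $\partial K_a$. The maximum of the same functional over functions that are
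constant on each $K_a$ is $q^TPq$.

Near $K_a$, the unconstrained maximizer is the sum of a function that is constant on
$K_a$ and a harmonic function with gradient $O(|q|)$. We can make it constant on
$K_a$ by a correction supported in $B(x_a,2\eps)$ with gradient $O(|q|)$. This lowers
the functional by $O(\eps^2|q|^2)$. Hence
\[
 q^TPq=Q_\eps(q)+O(\eps^2|q|^2).
\]

Write $q=k-(1,1,0,0)$, so that $\sum k_a=2$. Rescale the variables by positive
constants depending on $\eps$, and divide by a monomial. Then $\Theta$ becomes
\[
 \sum_{k_0+\dots+k_3=2}\eps^{\frac\beta2\sum_ak_a(k_a-1)}\,e^{O(\eps^2|k|^2)}
 \prod_{a<b}|x_a-x_b|^{\beta k_ak_b}\prod_az_a^{k_a}.
\]
As $\eps\to0$ only the terms with $k\in\{0,1\}^4$ survive. The sum converges locally
uniformly to the polynomial \eqref{eq:square} with $b=\beta>2$, where we identify
the indices $0$ and $4$. That polynomial vanishes at $z_1=z_3=e^{i\varphi}$,
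$z_2=z_4=e^{-i\varphi}$ when $\cos2\varphi=-2^{1-\beta/2}$, and this equation has a
solution $\varphi\in(0,\pi/2)$. By Hurwitz's theorem, for small $\eps$ the function
$\Theta$ has a zero with all $\Real z_a>0$. This completes the proof of
Theorem~\ref{thm:theta}.\qed

\end{document}
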